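\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\def\F{{\mathbb F}}
\def\E{{\mathbb E}}
\def\Prob{{\mathbb P}}
\def\HH{{\mathbf H}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}
\def\cP{{\mathcal P}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\cY{{\mathcal Y}}
\def\cZ{{\mathcal Z}}
\def\bv{{\mathbf v}}
\def\bx{{\mathbf x}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\eps{\varepsilon}

\begin{document}

\title[Character sums over arbitrary short intervals]{On character sums over arbitrary short intervals in function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be an irreducible polynomial of norm $Q$ over a fixed finite field. We estimate character sums modulo $P$ over intervals of size $Q^{\varepsilon}$ in arbitrary position, far below the ranges of P\'olya--Vinogradov and Burgess. In characteristic $2$ and $3$ we show that on each such interval all but $Q^{\delta}$ characters have a power saving. In every characteristic we give a nontrivial bound for every nonprincipal character. Both results allow rational arguments and include incomplete Kloosterman sums. They rest on the fact that the values of a random subspace polynomial on a short interval have nearly full entropy.
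\end{abstract}

\maketitle

\section{Introduction}
Let $\chi$ be a primitive character to an integer modulus $Q$ and put
$$S(\chi,M,N)=\sum_{M<x\le M+N}\chi(x).$$
The P\'olya--Vinogradov inequality bounds this sum by a multiple of $Q^{1/2}\log Q$. Kerr~\cite{Kerr} obtained the constant $1/\pi^2+o(1)$ for cubefree $Q$ by using the Burgess bound, and Montgomery and Vaughan~\cite{MV} showed that the Generalized Riemann Hypothesis gives the optimal order $Q^{1/2}\log\log Q$. A zero-free half-plane~\cite{OAI} and then the hypothesis itself (see~\cite{Banks}) have recently been announced. Neither is used here.

These advances leave open the problem of short intervals in arbitrary position. One expects cancellation for every $M$ once $N\ge Q^{\eps}$, and the weakest form of this is Vinogradov's conjecture on gaps between quadratic nonresidues. For prime $Q$, Burgess~\cite{Bur} obtained cancellation for $N\ge Q^{1/4+\eps}$. Only the logarithmic factors in his unconditional bound have been improved, see~\cite{KPT}, and the Riemann Hypothesis is not known to lower the exponent $1/4$. For general sums of $\chi(F(x))$ and for Kloosterman sums, cancellation is known only above $Q^{1/2}$, see~\cite{FKMRRS}. A recent step past the square root for bilinear sums is given in~\cite{Paley}.

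One may also fix the interval and ask how many characters can fail to cancel. Bourgain, Garaev, Konyagin and Shparlinski~\cite{BGKS} estimated the $2r$-th moment over $\chi$ optimally for $N$ up to about $Q^{1/r^2}$. For $N=Q^{\eps}$ this leaves $Q^{1-O(\sqrt{\eps})}$ possible exceptions.

The same barriers occur in $\F_q[T]$, where the Riemann Hypothesis is a theorem of Weil. Sawin and Shusterman~\cite{SS1,SS2} overcame them by geometric methods and obtained power savings on intervals of size $Q^{\eps}$, for characters and for more general trace functions. Their results require $q$ to be large in terms of $\eps$, and so do not reach arbitrarily short intervals over any one field.

Here we work in $\F_q[T]$ with $q$ fixed and $\eps$ arbitrarily small. In characteristic $2$ and $3$ we bound a high moment over the characters optimally up to a factor $Q^{\delta}$, which leaves at most $Q^{\delta}$ exceptions to a power saving. In every characteristic we prove a nontrivial bound with no exceptions. This second bound saves only a proportion $(\log Q)^{-O(1)}$ of the interval. We do not obtain cancellation for every character, and the method does not apply to the integers.

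Our starting point is that for an additive subgroup $W$ the product
$$L(X)=\prod_{w\in W}(X+w)$$
is an additive polynomial. This goes back to Ore~\cite{Ore}, and Ben-Sasson and Kopparty~\cite{BK} have used it to show that certain functions are nonconstant on affine subspaces. Multiplicative information about an interval $I$ therefore passes to each of the affine subspaces $L(I)$. The main work is to show that these subspaces spread over almost the whole field as $W$ varies. If they did not, the theorem of Gowers, Green, Manners and Tao~\cite{GGMT} would place many of them close to one subspace $U$. We then construct nearly as many additive polynomials mapping the interval close to $U$ as interpolation allows. Such a family must overlap its own dilates by powers of $T$, and this produces a nonzero additive polynomial of small order which maps the whole field close to $U$.

\section{Main results}
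Fix a power $q$ of a prime $p$. Let $P\in\F_q[T]$ be irreducible and write
$$K=\F_q[T]/(P),\qquad Q=|K|=p^n.$$
An \emph{interval} is a subset of $K$ of the form
$$I=M+V,\qquad V=\{f \bmod P \ :\ \deg f<m\},$$
with $M\in K$ and $1\le m\le\deg P$. The degree of a rational function is the larger of the degrees of its numerator and denominator. Zeros and poles always mean finite ones, in an algebraic closure of $K$. In the sums below we omit the zeros and poles of $F$ and the poles of $G$.

\begin{theorem}
\label{thm:main1}
Suppose $p\le 3$. For any $\eps,\delta>0$ and $d\ge1$ there is an integer $r$ such that the following holds for sufficiently large $Q$. Let $I$ be an interval with $|I|\ge Q^{\eps}$. Let $F,G\in K(X)$ have degree at most $d$, where $F$ is nonconstant and $G$ has a pole. Then
\begin{align*}
\sum_{\chi}\Big|\sum_{x\in I}\chi(F(x))\Big|^{2r}\le Q^{\delta}|I|^{2r},\qquad
\sum_{\psi}\Big|\sum_{x\in I}\psi(G(x))\Big|^{2r}\le Q^{\delta}|I|^{2r},
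\end{align*}
where $\chi$ runs over the multiplicative and $\psi$ over the additive characters of $K$. In particular, the inner sums are at most $|I|Q^{-\delta/2r}$ in absolute value for all but $Q^{2\delta}$ characters.
\end{theorem}

The trivial character alone contributes $(1+o(1))|I|^{2r}$ to each moment. Orthogonality and H\"older's inequality, together with the fact that $K^*$ has $Q^{o(1)}$ subgroups, give the following.

\begin{cor}
Under the hypotheses of Theorem~\ref{thm:main1} there is $\eta>0$, depending only on $q,\eps,\delta$ and $d$, such that $F(x)$ has multiplicative order at least $Q^{1-\delta}$ for all but $|I|Q^{-\eta}$ elements $x\in I$.
\end{cor}

Our second result holds for all characters and all $q$.

\begin{theorem}
\label{thm:main2}
For any $\eps>0$ there is $C=C(q,\eps)$ such that the following holds for sufficiently large $Q$. Let $\chi$ be a multiplicative and $\psi$ a nontrivial additive character of $K$. Let $F\ne0$ and $G$ in $K(X)$ have degree at most $d$, where $1\le d\le n/C$. Suppose that $F$ has a zero or pole whose order is not divisible by the order of $\chi$, or that $G$ has a pole whose order is not divisible by $p$. Then for every interval $I$ with $|I|\ge Q^{\eps}$ we have
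$$\Big|\sum_{x\in I}\chi(F(x))\psi(G(x))\Big|\le\left(1-\frac{1}{(p^dn)^{C}}\right)|I|.$$
\end{theorem}

For odd $q$, taking $F=X$ and $G=0$ shows that every interval $I$ of size $Q^{\eps}$ contains at least $|I|(\log Q)^{-O(1)}$ quadratic residues and as many nonresidues. This contains the analogue of Vinogradov's conjecture on gaps.

\section{Preliminary estimates}
From now on logarithms are to base $p$, and subspaces, dimensions and linear independence are over $\F_p$. We assume $\eps\le 1$ and write $h=\dim V$, so that $\eps n\le h\le n$. Implied constants may depend on $q$ and $\eps$.

We write $\HH$ for Shannon entropy. If $X$ always lies in a set $\cT$, and lies in a set $\cS$ whenever an event $\cE$ occurs, then
\begin{equation}
\label{eq:fano}
\HH(X)\le 1+\Prob(\cE)\log|\cS|+(1-\Prob(\cE))\log|\cT|.
\end{equation}

The following is a form of the polynomial Freiman--Ruzsa theorem.
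\begin{lemma}
\label{lem:pfr}
Let $X$ be a random element of $K$ and $X'$ an independent copy. There is a subspace $U$ such that
$$|\dim U-\HH(X)|+\HH(X\bmod U)\ll \HH(X-X')-\HH(X).$$
\end{lemma}
\begin{proof}
The entropy form of the main theorem of~\cite{GGMT} gives a subspace $U$ such that, for $Y$ uniform on $U$ and independent of $X$,
$$\HH(X-Y)-\tfrac12\HH(X)-\tfrac12\HH(Y)\ll \HH(X-X')-\HH(X).$$
The left side equals $a+b/2$, where $a=\HH(X\bmod U)\ge0$ and $b=\dim U-\HH(X)\ge -a$. Hence $a$ and $|b|$ are both at most $2(a+b/2)$.
\end{proof}

An \emph{additive polynomial} of order $s$ is a polynomial $\sum_{i\le s}a_iX^{p^i}$ over $K$ with $a_s\neq 0$. It is a linear map of $K$ whose kernel has dimension at most $s$. Hence the values at $s$ linearly independent points determine an additive polynomial of order less than $s$, and also a monic one of order $s$.

For subspaces $X,U\subseteq K$ let
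$$\Delta(A;X,U)=\dim X-\dim(X\cap A^{-1}U),$$
which is the dimension of the image of $A(X)$ in $K/U$. This quantity does not increase when $X$ is replaced by a subspace, and
\begin{equation}
\label{eq:defect}
\begin{split}
\Delta(A\pm A';X,U)&\le\Delta(A;X,U)+\Delta(A';X,U),\\
\Delta(B\circ A;X,U')&\le\Delta(A;X,U)+\Delta(B;U,U').
\end{split}
\end{equation}

\begin{lemma}
\label{lem:count}
If $\dim X\ge e+\ell+1$, then at most $2p^{\ell(\dim U+e)}$ additive polynomials $A$ of order less than $\ell$ satisfy $\Delta(A;X,U)\le e$.
\end{lemma}
\begin{proof}
For such an $A$, at least half of the $\ell$-tuples in $X\cap A^{-1}U$ are linearly independent. So $A$ maps at least $\frac12p^{\ell(\dim X-e)}$ independent $\ell$-tuples of $X$ into $U$. Each independent tuple is mapped into $U$ by at most $|U|^{\ell}$ polynomials.
\end{proof}

For $\bv=(v_1,\dots,v_s)\in K^s$ define
$$L_{\bv}(X)=\prod_{c_1,\dots,c_s\in\F_p}(X+c_1v_1+\dots+c_sv_s).$$
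For $s=1$ this is $X^p-v_1^{p-1}X$. By induction $L_\bv$ is a monic additive polynomial of order $s$, and for any further tuple $\bv'$
\begin{equation}
\label{eq:compose}
L_{(\bv,\bv')}=L_{L_\bv(\bv')}\circ L_\bv.
\end{equation}

Let $F\neq0$ and $G$ have degree at most $d$. We call the zeros and poles of $F$ and the poles of $G$ the \emph{singular points} of $(F,G)$. There are at most $3d$ of them. A tuple is \emph{regular} if it is linearly independent and its span contains no difference of two distinct singular points. The proportion of tuples in $V^D$ which are not regular is at most
\begin{equation}
\label{eq:regular}
10d^2p^{D-h}.
\end{equation}

\begin{lemma}
\label{lem:norm}
Let $\bv$ be a regular tuple with span $W$, and let $L=L_\bv$. There are $F_W,G_W\in K(X)$ of degree at most $d$ such that
$$F_W(L(X))=\prod_{w\in W}F(X+w),\qquad G_W(L(X))=\sum_{w\in W}G(X+w).$$
The singular points of $(F_W,G_W)$ are the points $L(\alpha)$ with $\alpha$ singular for $(F,G)$. The order of $F_W$ and the order of the pole of $G_W$ at $L(\alpha)$ are those of $F$ and $G$ at $\alpha$.
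\end{lemma}
\begin{proof}
The right sides are invariant under translation by $W$, and the fixed field of these translations is $K(L(X))$. This gives $F_W$ and $G_W$. The right sides have degree at most $d|W|$ and $\deg L=|W|$, which gives the degree bound. The other assertions hold because $L'$ is a nonzero constant and each coset of $W$ contains at most one singular point.
\end{proof}

The following is Weil's bound, see~\cite{Del}.
\begin{lemma}
\label{lem:weil}
Let $F\ne0$ and $G$ have degree at most $d$, with $d\ge 1$ arbitrary, and satisfy the condition on zeros and poles in Theorem~\ref{thm:main2}. Then
$$\sum_{x\in K}\chi(F(x))\psi(G(x))\ll dQ^{1/2}.$$
\end{lemma}

We also need the weighted Balog--Szemer\'edi--Gowers theorem. For a proof see the account of the Bourgain--Gamburd method in~\cite{TaoBook}, where the set $\cH$ is an $R^{O(1)}$-approximate subgroup.
\begin{lemma}
\label{lem:bsg}
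Let $\nu$ be a symmetric probability measure on a finite group with $\|\nu*\nu\|_2\ge\|\nu\|_2/R$, where $R\ge2$. There are a set $\cH$ and an element $a$ such that $\nu(a\cH)\ge R^{-O(1)}$ and $|\cH^j|\le R^{O(j)}\|\nu\|_2^{-2}$ for all $j\ge1$.
\end{lemma}

The next lemma is a standard consequence of the cap set theorem. It is the only place where we use the assumption $p\le3$.
\begin{lemma}
\label{lem:flats}
Let $p\le3$ and $D\ge1$. There is a constant $C_D\ge1$ such that for any $I'\subseteq I$ of density $\alpha$, a proportion at least $(\alpha/2)^{C_D}$ of the tuples $(x,v_1,\dots,v_D)\in I\times V^D$ satisfy $x+\F_pv_1+\dots+\F_pv_D\subseteq I'$.
\end{lemma}
\begin{proof}
First let $D=1$. For $p=2$ the proportion is $\alpha^2$. For $p=3$, Ellenberg and Gijswijt~\cite{EG} have shown that a subset of $\F_3^t$ containing no line has size $O(2.756^t)$. Choose $t\ll\log(2/\alpha)$ so that every subset of density at least $\alpha/2$ contains a line. The preimage of $I'$ under a random affine map $\F_3^t\to I$ has this density with probability at least $\alpha/2$. There are fewer than $9^t$ parametrized lines in $\F_3^t$, and each has a uniformly distributed image. So the required proportion is at least $9^{-t}\alpha/2$.

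For $D>1$, apply the case $D-1$ to the sets $\{x: x+\F_pv_D\subseteq I'\}$ and use convexity.
\end{proof}

\section{Estimate for the dimension of a subspace}
Here we show that a subspace must be large if it nearly contains the images of $V$ under many additive polynomials. This is the only part of the argument which distinguishes an interval from a general affine subspace. The second step of the proof is the usual passage to a spread subfamily, as in~\cite{ALWZ}, and the third is modelled on the leftover hash lemma~\cite{ILL}.

\begin{lemma}
\label{lem:dimension}
There is $c=c(q,\eps)>0$ with the following property. Let $s,w$ be integers and $e$ a real number satisfying
$$1\le w\le cs,\qquad s\le e\le cn,$$
and let $U_0,U_1$ be subspaces of $K$. Let $\Omega\subseteq V^s$ be a set of linearly independent tuples with
$$|\Omega|\ge p^{s(h-e)},\qquad \Delta(L_\bv;V,U_0)\le e\quad(\bv\in\Omega).$$
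Let $\cB$ be a nonempty set of monic additive polynomials of order $w$ with
$$|\cB|=p^{\theta w},\qquad \Delta(B;U_0,U_1)\le e\quad(B\in\cB).$$
Then
$$\dim U_1\ge(1-c)\theta+cn-O(e).$$
\end{lemma}

\begin{proof}
Put
$$J=\lceil 3/\eps\rceil,\qquad \gamma=\frac{1}{10J},\qquad \kappa=\frac{\eps\gamma}{3}.$$
We take $c$ small in terms of $q$ and $\eps$. Note that $n\ge c^{-2}$ and $0\le\theta\le n$.

\medskip
\emph{Step 1.} We construct a random additive polynomial $A$ of order at most $s$, with $\Delta(A;V,U_0)\le e/\kappa$, and points $y_1,\dots,y_t$, with $(1-\gamma)s\le t\le s$, such that
\begin{equation}
\label{eq:step1}
\HH(A(y_j)\mid A(y_1),\dots,A(y_{j-1}))\ge\kappa n\qquad(1\le j\le t).
\end{equation}

For $S\subseteq\{1,\dots,s\}$ and $\bx\in\Omega$, let $\Omega(\bx,S)$ be the set of $\bv\in\Omega$ with $v_i=x_i$ for all $i\in S$. For each $S$, fewer than $2^{-s}|\Omega|$ tuples $\bx$ fail to satisfy
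$$|\Omega(\bx,S)|\ge2^{-s}p^{-h|S|}|\Omega|.$$
We may therefore fix $\bx\in\Omega$ which satisfies this for every $S$.

Let $A_S$ be uniform on $\{L_\bv:\bv\in\Omega(\bx,S)\}$. It vanishes at $x_i$ for $i\in S$. Since $L_\bv$ determines the span of $\bv$, each polynomial arises from at most $p^{s^2}$ tuples. Hence if $|S|\le(1-\gamma)s$ then
$$\HH(A_S)\ge\gamma sh-se-s-s^2\ge2\kappa sn.$$
Select points from $x_1,\dots,x_s$ one at a time, requiring the value of $A_S$ at each new point to have entropy at least $\kappa n$ given its values at the points already selected. Suppose that this stops after $t'$ points. Since $A_S$ is determined by its values at $x_1,\dots,x_s$, we have $\HH(A_S)\le t'n+\kappa sn$, so $t'\ge\kappa s$. The selected indices are distinct and lie outside $S$.

Start with $S=\varnothing$, add the selected indices to $S$, and repeat until $|S|>(1-\gamma)s$. There are at most $1/\kappa$ rounds. Let $A$ be the sum of independent samples of the polynomials $A_S$ used, and let $y_1,\dots,y_t$ be the selected points in order. To check~\eqref{eq:step1}, condition on all summands except the one for which $y_j$ was selected, and note that this summand vanishes at the points from earlier rounds. The bound for $\Delta$ follows from~\eqref{eq:defect}.

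\medskip
\emph{Step 2.} We find a nonempty $\cB'\subseteq\cB$ and a subspace $N$ of dimension less than $w$ such that, for $B$ uniform on $\cB'$,
\begin{equation}
\label{eq:step2}
\Prob(B(y)=a)\le p^{-\theta}\qquad(y\in K\setminus N,\ a\in K).
\end{equation}
Start with $\cB'=\cB$ and $N=0$. If~\eqref{eq:step2} fails for some $y$ and $a$, keep only those $B$ with $B(y)=a$ and adjoin $y$ to $N$. After $w$ such steps more than one polynomial would remain, and these would agree at $w$ linearly independent points. This is impossible, so the process stops earlier.

\medskip
\emph{Step 3.} Let $r=r(\eps)$ be a large integer. Take copies $A_1,\dots,A_r$ of $A$ and uniform elements $B_1,\dots,B_r$ of $\cB'$, all independent, and put
$$\Psi=B_1\circ A_1+\dots+B_r\circ A_r,\qquad \ell=s+w+1,\qquad e_1=r(1+1/\kappa)e.$$
By~\eqref{eq:defect}, $\Psi$ lies in the set $\cA$ of additive polynomials of order less than $\ell$ with $\Delta(\,\cdot\,;V,U_1)\le e_1$. We show that
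\begin{equation}
\label{eq:step3}
\log|\cA|\ge s\big((1-2\gamma)\theta-1\big).
\end{equation}

Fix $j\le t$ and write $X_i=A_i(y_j)$ and $\Pi_i=(A_i(y_1),\dots,A_i(y_{j-1}))$. Let $X$, $\Pi$ and $\mathbf B$ denote the $r$-tuples of the $X_i$, $\Pi_i$ and $B_i$. Let $\pi_i$ be the mass which the conditional law of $X_i$ given $\Pi_i$ assigns to the coset $X_i+N$. Let $X'$ be a copy of $X$ which is conditionally independent of $(X,\mathbf B)$ given $\Pi$, and let $\cE$ be the event $\sum_iB_i(X_i-X_i')=0$. If $X_i-X_i'\notin N$ for some $i$ then~\eqref{eq:step2} applies to $B_i$. Hence
$$\Prob(\cE\mid X,\Pi)\le p^{-\theta}+\pi_1\cdots\pi_r,$$
and by Jensen's inequality
\begin{equation}
\label{eq:hash}
\begin{split}
\HH(\Psi(y_j)\mid\mathbf B,\Pi)&=-\E\log\Prob(\cE\mid\mathbf B,X,\Pi)\\
&\ge\E\min\Big(\theta,\sum_{i=1}^r\log\frac1{\pi_i}\Big)-1.
\end{split}
\end{equation}

Let $\rho=\Prob(\pi_i<p^{-\kappa n/4})$. Given $\Pi_i$, at most $p^{\kappa n/4}$ cosets have mass at least $p^{-\kappa n/4}$. So~\eqref{eq:step1} and~\eqref{eq:fano} give
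$$\frac{\kappa n}{2}\le\kappa n-w\le\HH(X_i\bmod N\mid\Pi_i)\le1+\frac{\kappa n}{4}+\rho n,$$
and therefore $\rho\ge\kappa/5$. The $\pi_i$ are independent. If $r$ is large, then with probability at least $1-\gamma$ at least $4/\kappa$ of them are less than $p^{-\kappa n/4}$. In that case the sum in~\eqref{eq:hash} is at least $n\ge\theta$. Hence
$$\HH(\Psi(y_j)\mid\mathbf B,\Pi)\ge(1-\gamma)\theta-1.$$
Since $\mathbf B$ and $\Pi$ determine $\Psi(y_1),\dots,\Psi(y_{j-1})$, summing over $j$ gives $\HH(\Psi)\ge t((1-\gamma)\theta-1)$. This implies~\eqref{eq:step3}.

\medskip
\emph{Step 4.} Let $\tau=T^{\lfloor m/2\rfloor}\bmod P$, and let $V'$ consist of the residues of polynomials of degree less than $\lfloor m/2\rfloor$. Then
$$V'+\tau V'\subseteq V,\qquad \dim V'\ge\frac{\eps n}{3},\qquad \sum_{i=0}^{J-1}\tau^iV'=K.$$
Let $\cA_i=\{\Psi(\tau^{-i}X):\Psi\in\cA\}$, so that $\Delta(\Psi_i;\tau^iV,U_1)\le e_1$ for $\Psi_i\in\cA_i$. Consider the map on $\cA_0\times\dots\times\cA_{J-1}$ given by
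\begin{equation}
\label{eq:map}
(\Psi_0,\dots,\Psi_{J-1})\longmapsto(\Psi_1-\Psi_0,\dots,\Psi_{J-1}-\Psi_{J-2}).
\end{equation}

Suppose first that two distinct tuples $(\Psi_i)$ and $(\Psi_i')$ have the same image. Then $\Theta=\Psi_i-\Psi_i'$ is nonzero and does not depend on $i$, so $\Delta(\Theta;\tau^iV',U_1)\le2e_1$ for all $0\le i<J$. Hence $\Delta(\Theta;K,U_1)\le2Je_1$. Since $\dim\Theta(K)\ge n-\ell$, we obtain
\begin{equation}
\label{eq:case1}
\dim U_1\ge n-O(e).
\end{equation}

Suppose next that~\eqref{eq:map} is injective. Since $\tau^iV'\subseteq\tau^iV\cap\tau^{i-1}V$, we have $\Delta(\Psi_i-\Psi_{i-1};\tau^iV',U_1)\le2e_1$. Lemma~\ref{lem:count} gives
$$J\log|\cA|\le(J-1)\ell(\dim U_1+2e_1+1).$$
Using~\eqref{eq:step3} and $s\ge(1-\gamma)\ell$, we get
\begin{equation}
\label{eq:case2}
\dim U_1\ge\Big(1+\frac1J\Big)(1-3\gamma)\theta-O(e)\ge\Big(1+\frac1{2J}\Big)\theta-O(e).
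\end{equation}

In either case, the image of $V$ under a single polynomial $B\circ L_\bv$ shows that $\dim U_1\ge\eps n-O(e)$. We use this when $\theta\le\eps n/2$, and~\eqref{eq:case1} or~\eqref{eq:case2} otherwise, to obtain
$$\dim U_1\ge\min\Big(n,\theta+\frac{\eps n}{4J}\Big)-O(e).$$
For $c\le\eps/4J$ the minimum is at least $\theta+c(n-\theta)$, as required.
\end{proof}

\section{Estimate for the entropy of a subspace polynomial}
Both theorems will be deduced from the following estimate.

\begin{lemma}
\label{lem:entropy}
For any $\delta>0$ there are an integer $C_0$ and a number $\eta>0$, depending only on $q,\eps$ and $\delta$, with the following property. Let $k\ge1$ and $D=C_0k\le n$. Let $(v_1,\dots,v_D)$ be a random element of $V^D$ whose law is invariant under $\mathrm{GL}_D(\F_p)$ and whose entropy is at least $Dh-\eta n$. Write $L_s=L_{(v_1,\dots,v_s)}$. Then there is $s\le D-2k$ such that, for every random variable $\Xi$ with $\HH(\Xi)\le\delta kn$,
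$$\max_{s+k<j\le s+2k}\HH\big(L_s(v_j)\mid L_s(v_{s+1}),\dots,L_s(v_{s+k}),\Xi\big)\ge(1-2\delta)n.$$
\end{lemma}

Throughout this section $(v_1,\dots,v_D)$ has an invariant law. For $s+j<D$ we write
$$\lambda(s,j)=\HH\big(L_s(v_{s+j+1})\mid L_s(v_{s+1}),\dots,L_s(v_{s+j})\big).$$
By invariance, any $j+1$ distinct indices greater than $s$ give the same value. We have
\begin{equation}
\label{eq:monotone}
\lambda(s,j+1)\le\lambda(s,j),\qquad \lambda(s,j+1)\le\lambda(s+1,j)+1.
\end{equation}
The first inequality holds because conditioning reduces entropy. For the second, note that by~\eqref{eq:compose}, once $L_s(v_{s+1})$ is known, $L_{s+1}(x)$ is a function of $L_s(x)$ which is at most $p$-to-one.

The submodularity argument in the next lemma is that of Tao's entropic Balog--Szemer\'edi--Gowers theorem~\cite{TaoEnt}.

\begin{lemma}
\label{lem:subspace}
Let $j\ge1$, $Z=(L_s(v_{s+1}),\dots,L_s(v_{s+j}))$ and $Y=L_s(v_{s+j+1})$. There is a subspace $U$, depending only on $Z$, such that
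$$|\E\dim U-\lambda(s,j)|+\HH(Y\bmod U\mid Z)\ll\lambda(s,j-1)-\lambda(s,j).$$
\end{lemma}
\begin{proof}
Write $Z=(Z',X)$ with $X=L_s(v_{s+j})$. Let $Y_1,Y_2$ be conditionally independent copies of $Y$ given $Z$. Each of the pairs $(Y_1,Y_2)$ and $(Y_1+X,Y_2+X)$ determines $Y_1-Y_2$, and together they determine $(Y_1,Y_2,X)$. By submodularity
\begin{align*}
\HH(Y_1-Y_2\mid Z')&+\HH(Y_1,Y_2,X\mid Z')\\
&\le\HH(Y_1,Y_2\mid Z')+\HH(Y_1+X,Y_2+X\mid Z').
\end{align*}
By invariance and the additivity of $L_s$, each of $X$, $Y_i$ and $Y_i+X$ has entropy $\lambda(s,j-1)$ given $Z'$. So the right side is at most $4\lambda(s,j-1)$, while the second term on the left equals $\lambda(s,j-1)+2\lambda(s,j)$. Hence
$$\HH(Y_1-Y_2\mid Z)-\HH(Y\mid Z)\le3\big(\lambda(s,j-1)-\lambda(s,j)\big).$$
We now apply Lemma~\ref{lem:pfr} for each value of $Z$ and average.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
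Let $R$ be a large integer and put $\eta=1/R$ and $C_0=3R^{R+2}$. Implied constants will not depend on $R$. Define
$$w_i=R^{R+1-i}k,\qquad s_i=w_0+\dots+w_{i-1}.$$
The numbers $\lambda(s_i,4w_i)$ with $1\le i\le R+1$ lie in $[0,n]$. So there is $1\le i\le R$ with $\lambda(s_{i+1},4w_{i+1})\le\lambda(s_i,4w_i)+\eta n$. Write
$$s=s_i,\qquad w=w_i,\qquad k_1=4w_{i+1},\qquad\lambda=\lambda(s,4w).$$
Then $k\le w\le\eta s$, $s\le\eta n$, $k_1=4\eta w$ and $s+4w<D$. By~\eqref{eq:monotone},
\begin{equation}
\label{eq:sandwich}
\begin{split}
\lambda\le\lambda(s,2w)\le\lambda(s,2w-1)&\le\lambda(s+w,k_1+1)+w\\
&\le\lambda(s+w,k_1)+w\le\lambda+2\eta n.
\end{split}
\end{equation}
We will show that
\begin{equation}
\label{eq:goal}
\lambda\ge n-O(\eta^{1/6}n).
\end{equation}

Put $\bv=(v_1,\dots,v_s)$. By~\eqref{eq:compose} we have $L_{s+w}=B\circ L_s$, where $B$ is monic of order $w$, is determined by $L_s(v_{s+1}),\dots,L_s(v_{s+w})$, and vanishes at these points. Choose coordinates
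$$a_1,\dots,a_{2w},\quad b_1,\dots,b_{k_1+1},\quad u$$
of our random tuple, with distinct indices greater than $s+w$, and let
$$Z_0=(L_s(a_j))_{j\le 2w},\quad Z_1=(L_{s+w}(b_j))_{j\le k_1+1},\quad Z=(Z_0,Z_1),\quad Y=L_s(u).$$
By Lemma~\ref{lem:subspace} and~\eqref{eq:sandwich} there are subspaces $U_0$ and $U_1$, depending only on $Z$, such that
\begin{equation}
\label{eq:dims}
\E\dim U_0=\lambda+O(\eta n),\qquad\E\dim U_1=\lambda+O(\eta n),
\end{equation}
and
\begin{equation}
\label{eq:mods}
\HH(Y\bmod U_0\mid Z)+\HH(B(Y)\bmod U_1\mid Z)\ll\eta n.
\end{equation}

We check that the hypotheses of Lemma~\ref{lem:dimension} hold on average. The entropy of $u$ given all the other coordinates is at least $h-\eta n$. So by~\eqref{eq:mods}
$$h-\eta n\le\HH(u\mid L_s,Z)\le\E\dim(V\cap L_s^{-1}U_0)+O(\eta n).$$
The pair $(B,Z)$ is determined by the values of $L_s$ at no more than $4w$ coordinates other than $u$, all of index greater than $s$. Given $(B,Z)$, the two residues in~\eqref{eq:mods} determine $Y$ modulo $U_0\cap B^{-1}U_1$. Hence
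$$\lambda\le\HH(Y\mid B,Z)\le\E\dim(U_0\cap B^{-1}U_1)+O(\eta n).$$
With~\eqref{eq:dims}, these two bounds give
\begin{equation}
\label{eq:avdefect}
\E\,\Delta(L_s;V,U_0)+\E\,\Delta(B;U_0,U_1)\ll\eta n.
\end{equation}

Next, the points $L_s(v_{s+1}),\dots,L_s(v_{s+w})$ have joint entropy at least $w\lambda$ given $Z_0$, and each is one of at most $p^w$ roots of $B$. Therefore
\begin{equation}
\label{eq:HB}
\HH(B\mid Z)\ge w\lambda-w^2-\HH(Z_1)\ge w(\lambda-O(\eta n)).
\end{equation}
Since $\HH(\bv)\ge sh-\eta n$ and $\HH(Z)\le3wn$, we also have
\begin{equation}
\label{eq:Hv}
\HH(\bv\mid Z)\ge s(h-4\eta n).
\end{equation}
At most $p^{sh-(h-s)}$ tuples in $V^s$ are linearly dependent. So by~\eqref{eq:fano}, $\bv$ is linearly dependent with probability $O(\eta)$.

Put $e=\eta^{1/3}n$. Let $\cE$ be the event that $\bv$ is linearly independent and that $\Delta(L_s;V,U_0)$ and $\Delta(B;U_0,U_1)$ are both at most $e$. By~\eqref{eq:avdefect}, $\Prob(\cE)=1-O(\eta^{2/3})$. Call a value $z$ of $Z$ \emph{typical} if
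$$\Prob(\cE\mid Z=z)\ge1-\eta^{1/2},\qquad\HH(\bv\mid Z=z)\ge s(h-\eta^{1/2}n).$$
We always have $\HH(\bv\mid Z=z)\le sh$. So by~\eqref{eq:Hv} and Markov's inequality, $Z$ is typical with probability $1-O(\eta^{1/6})$.

For typical $z$, let $\Omega$ and $\cB$ be the sets of values taken by $\bv$ and $B$ when $Z=z$ and $\cE$ occurs. By~\eqref{eq:fano},
$$\log|\Omega|\ge s(h-e),\qquad\log|\cB|\ge\HH(B\mid Z=z)-we.$$
For large $R$, Lemma~\ref{lem:dimension} applies and gives
$$\dim U_1\ge(1-c)\frac{\HH(B\mid Z=z)}{w}+cn-O(e).$$
For other $z$ this holds trivially with $O(n)$ in place of $O(e)$. Averaging over $z$ and using~\eqref{eq:dims} and~\eqref{eq:HB}, we get
$$\lambda\ge(1-c)\lambda+cn-O(\eta^{1/6}n),$$
which proves~\eqref{eq:goal}.

Choose $R$ so large that $\lambda\ge(1-\delta)n$. Since $2k\le4w$, the $k$ values $L_s(v_j)$ with $s+k<j\le s+2k$ have joint entropy at least $(1-\delta)kn$ given $L_s(v_{s+1}),\dots,L_s(v_{s+k})$. Conditioning on $\Xi$ lowers this by at most $\delta kn$, and the result follows by subadditivity.
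\end{proof}

We will use the lemma with the following choice of $\Xi$. Let $F,G$ have degree at most $d$, let $x$ be a possibly random element of $K$, and let $W$ be the span of $v_1,\dots,v_s$. Put
\begin{equation}
\label{eq:Xi}
\Xi=(L_s(x),F_W,G_W)
\end{equation}
if $(v_1,\dots,v_D)$ is regular, and let $\Xi$ be a fixed extra symbol otherwise. Then $\Xi$ takes at most $Q^{4d+5}+1$ values. So $\HH(\Xi)\le\delta kn$ whenever $k\ge10d/\delta$.

\section{Proof of Theorem~\ref{thm:main1}}
We treat the two estimates together. For the first, replace $G$ by $0$ and let $f=F$ and $\Gamma=K^*$. For the second, replace $F$ by $1$ and let $f=G$ and $\Gamma=(K,+)$. In both cases we write $\Gamma$ multiplicatively. Let $I_0$ be the set of nonsingular points of $I$.

\begin{lemma}
\label{lem:growth}
There are $\eta_1>0$ and an integer $j_0$, depending only on $q,\eps,\delta$ and $d$, such that for large $Q$ every $I'\subseteq I_0$ with $|I'|\ge Q^{-\eta_1}|I|$ satisfies
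$$|\{f(x_1)\cdots f(x_{j_0})\ :\ x_1,\dots,x_{j_0}\in I'\}|\ge Q^{1-\delta/2}.$$
\end{lemma}
\begin{proof}
Take $C_0$ and $\eta$ from Lemma~\ref{lem:entropy} with $\delta/5$ in place of $\delta$. We may assume $\eta\le\eps/2$. Put
$$k=\lceil50d/\delta\rceil,\qquad D=C_0k,\qquad j_0=p^D.$$
Let $(x,v_1,\dots,v_D)$ be uniform among the tuples in $I\times V^D$ with
$$x+\F_pv_1+\dots+\F_pv_D\subseteq I'.$$
By Lemma~\ref{lem:flats}, these tuples have density at least $Q^{-\eta}$ if $\eta_1$ is small. Hence $(v_1,\dots,v_D)$ has entropy at least $Dh-\eta n$, and by~\eqref{eq:regular} it is regular with probability $1-o(1)$. Its law is invariant under $\mathrm{GL}_D(\F_p)$. Lemma~\ref{lem:entropy}, with $\Xi$ as in~\eqref{eq:Xi}, gives $s<j\le D$ such that
$$\HH(L_s(v_j)\mid\Xi)\ge(1-2\delta/5)n.$$

Let $\cP$ be the set of products of $p^s$ elements of $f(I')$. When the tuple is regular, Lemma~\ref{lem:norm} gives
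$$f_W(L_s(x)+L_s(v_j))=\prod_{w\in W}f(x+v_j+w)\in\cP,$$
where $f_W$ is nonconstant of degree at most $d$. Given $\Xi$, this confines $L_s(v_j)$ to a set of size at most $d|\cP|$. By~\eqref{eq:fano},
$$(1-2\delta/5)n\le\log|\cP|+o(n).$$
The size of a product set does not decrease with the number of factors, and $p^s\le j_0$, so the lemma follows.
\end{proof}

We now use the flattening argument of Bourgain and Gamburd~\cite{BG}. Let $\mu$ be the law of $f(x)$ for $x$ uniform on $I_0$. Let $\nu$ be the law of $f(x)f(x')^{-1}$, where $x'$ is an independent copy of $x$. Let $\gamma>0$ be small and put $i_0=\lceil1/\gamma\rceil$.

Every probability measure on $\Gamma$ has $\ell_2$ norm between $Q^{-1/2}$ and $1$. Hence for some $t=2^i$ with $0\le i\le i_0$ the convolution powers of $\nu$ satisfy
$$\|\nu^{*2t}\|_2\ge Q^{-\gamma}\|\nu^{*t}\|_2.$$
Apply Lemma~\ref{lem:bsg} to $\nu^{*t}$. Since $\nu^{*t}$ is an average of translates of $\mu$, we obtain a set $\cH$ and an element $a$ with
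$$\mu(a\cH)\ge Q^{-O(\gamma)},\qquad|\cH^{j_0}|\le Q^{O(j_0\gamma)}\|\nu^{*t}\|_2^{-2}.$$
If $\gamma$ is small enough, Lemma~\ref{lem:growth} applies to $I'=\{x\in I_0:f(x)\in a\cH\}$ and gives $|\cH^{j_0}|\ge Q^{1-\delta/2}$. If $\gamma$ is also small in terms of $\delta/j_0$, it follows that $\|\nu^{*t}\|_2^2\le Q^{\delta-1}$. By Parseval's identity
$$\sum_{\xi\in\widehat\Gamma}\Big|\frac1{|I_0|}\sum_{x\in I_0}\xi(f(x))\Big|^{4t}=|\Gamma|\,\|\nu^{*t}\|_2^2\le Q^{\delta}.$$
Each average on the left has absolute value at most $1$, so the theorem holds with $r=2^{i_0+1}$. \qed

\section{Proof of Theorem~\ref{thm:main2}}
Take $C_0$ from Lemma~\ref{lem:entropy} with $\delta=1/10$, and put
$$k=100d+\lceil4\log n\rceil,\qquad D=C_0k.$$
If $C$ and $Q$ are large then $D\le\eps n/2$. Let $v_1,\dots,v_D$ be independent and uniform on $V$. By~\eqref{eq:regular} this tuple is regular with probability $1-o(1)$. Let $s$ be given by Lemma~\ref{lem:entropy}, let $\Xi$ be as in~\eqref{eq:Xi} with $x=M$, and write
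$$L=L_s,\qquad Z=(L(v_{s+1}),\dots,L(v_{s+k})).$$
For some $j>s+k$ we have
\begin{equation}
\label{eq:lower}
\HH(L(v_j)\mid Z,\Xi)\ge4n/5.
\end{equation}

Let $\Phi(x)=\chi(F(x))\psi(G(x))$, with $\Phi(x)=0$ at the singular points. For a regular tuple define $\Phi_W$ in the same way from $F_W$ and $G_W$. By Lemma~\ref{lem:norm},
\begin{equation}
\label{eq:product}
\Phi_W(L(x))=\prod_{w\in W}\Phi(x+w)\qquad(x\in K).
\end{equation}
Let $\cZ$ be the span of the entries of $Z$, which then has $p^k$ elements, and let
$$\cY=\Big\{y\in K\ :\ \Big|\sum_{z\in\cZ}\Phi_W(y+z)\Big|\ge\frac{p^k}{2}\Big\}.$$
This set depends only on $Z$ and $\Xi$.

We bound $|\cY|$ by the moment method of Davenport and Erd\H{o}s~\cite{DE}. Put $r=\lceil n/k\rceil$ and expand
$$\Sigma=\sum_{y\in K}\Big|\sum_{z\in\cZ}\Phi_W(y+z)\Big|^{2r}$$
as a sum over $(z_1,\dots,z_{2r})\in\cZ^{2r}$. By regularity the points $L(\alpha)-z$, with $\alpha$ singular for $(F,G)$ and $z\in\cZ$, are all distinct.

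Suppose some $z_i$ occurs exactly once. Apart from $O(rd)$ terms, the sum over $y$ is then a mixed sum with rational functions of degree at most $2rd$. By Lemma~\ref{lem:norm} it satisfies the hypothesis of Lemma~\ref{lem:weil} at one of the points $L(\alpha)-z_i$. The number of remaining tuples is at most $r^{2r}p^{rk}$. Hence
$$\Sigma\ll r^{2r}p^{rk}Q+rd\,p^{2rk}Q^{1/2}\ll rd\,p^{2rk}Q^{1/2},$$
since $r^2\le n^2\le p^{k/2}$ and $p^{rk}\ge Q$. As $r=o(n)$, this gives
\begin{equation}
\label{eq:Ybound}
|\cY|\ll4^rrd\,Q^{1/2}=Q^{1/2+o(1)}.
\end{equation}

Suppose now that the theorem fails, and put $\beta=(p^dn)^{-C}$. Then for some complex $\zeta$ with $|\zeta|=1$ the mean of $|\Phi(x)-\zeta|^2$ over $I$ is at most $2\beta$. Each fixed linear combination of $v_1,\dots,v_{s+k}$, when added to $M+v_j$, gives a uniform element of $I$. Let $y=L(M)+L(v_j)$, and let $\cE$ be the event that the tuple is regular. By~\eqref{eq:product} and the triangle inequality,
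$$\E\left(\mathbf 1_{\cE}\Big|\frac1{p^k}\sum_{z\in\cZ}\Phi_W(y+z)-\zeta^{p^s}\Big|\right)\le p^s(2\beta)^{1/2}.$$
Since $p^s\le p^D\le(p^dn)^{101C_0}$, the right side is $o(1)$ if $C>202C_0$.

Therefore, with probability $1-o(1)$, the tuple is regular and $L(v_j)$ lies in $\cY-L(M)$. This set is determined by $Z$ and $\Xi$, so~\eqref{eq:fano} and~\eqref{eq:Ybound} give
$$\HH(L(v_j)\mid Z,\Xi)\le n/2+o(n).$$
For large $Q$ this contradicts~\eqref{eq:lower}. \qed

\end{document}
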